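\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{On Anosov diffeomorphisms of aspherical manifolds with virtually special fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}

\begin{document}
\maketitle

\begin{abstract}
Let $N$ be a closed aspherical manifold whose fundamental group is virtually compact special and not virtually abelian. We prove that neither $N$ nor its product with any closed manifold carries a transitive Anosov diffeomorphism. This solves the Anosov--Smale classification problem for transitive diffeomorphisms of aspherical manifolds with virtually compact special fundamental group, a class which includes the manifolds obtained from right-angled Coxeter groups.
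\end{abstract}

\section{Introduction}

A diffeomorphism $f$ of a closed manifold $M$ is called {\it Anosov} if there is an invariant splitting $TM=E^s\oplus E^u$ such that $Df$ uniformly contracts $E^s$ and uniformly expands $E^u$. It is {\it transitive} if it has a dense orbit. Every known example is transitive, and is topologically conjugate to an affine automorphism of an infranilmanifold. Whether there are others is a problem going back to Anosov and Smale \cite{Sm}. It remains open for transitive diffeomorphisms of aspherical manifolds.

Franks \cite{Fr} and Manning \cite{Ma} solved the problem on infranilmanifolds, and Franks and Newhouse \cite{Ne} solved it when $E^s$ or $E^u$ has rank one. Ruelle and Sullivan \cite{RS} showed that the unstable foliation defines a homology class which is stretched by $f$. Yano \cite{Ya} deduced that negatively curved manifolds have no transitive Anosov diffeomorphisms. Gogolev and Lafont \cite{GL} and Neofytidis \cite{Neo} treated products of an infranilmanifold with certain aspherical manifolds whose fundamental groups have finite outer automorphism group. In negative curvature and dimension at least three, this finiteness comes from the theorems of Paulin \cite{Pa} and Bestvina--Feighn \cite{BF}. Much less is known without it. For instance, Gogolev and Lafont asked about the product of two hyperbolic surfaces, and Zhang \cite{Zh} answered them for transitive diffeomorphisms which have global product structure and are homotopic to a product of pseudo-Anosov maps.

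This paper deals with manifolds whose fundamental group is virtually {\it special}. By a special group we always mean the fundamental group of a compact special cube complex in the sense of Haglund and Wise \cite{HW}. Such groups need not be relatively hyperbolic, and their automorphisms may stretch homology classes exponentially. Both phenomena occur already for chargeless graph manifolds \cite{HP}. Our main theorem says that if $N$ is closed and aspherical, and $\pi_1(N)$ is virtually special but not virtually abelian, then $N\times F$ has no transitive Anosov diffeomorphism, whatever the closed manifold $F$ may be.

The main step is a homological substitute for Paulin's theorem. Using the limiting construction of Bestvina \cite{Be} and Paulin, we show that for an acylindrically hyperbolic special group without cyclic splittings, all exponential growth in homology comes from subgroups that normalize a non-trivial subgroup of a direct product. The Ruelle--Sullivan classes cannot come from such subgroups, because their lifts to every finite cover must intersect. Surface groups do have cyclic splittings, and for them we give a separate argument with unstable leaves.

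It follows that a closed aspherical manifold with virtually special fundamental group and a transitive Anosov diffeomorphism is homeomorphic to a flat manifold, and that the diffeomorphism is conjugate to an affine one. The theorem applies to the right-angled manifolds of Davis \cite{Da}, including those not covered by Euclidean space. Transitivity is essential to the proof, and we make no claim without it.

\section{Main Results}

Manifolds are connected, and homology has real coefficients.

Let $f$ be a transitive Anosov diffeomorphism of a closed $n$-manifold $M$, with topological entropy $h$, and put $k=\dim E^u$. By structural stability we may assume that $f$ is $C^\infty$. The map $f$ is mixing, and its unstable leaves are dense and have polynomial volume growth. A lift of a positive power of $f$ to a finite cover is again transitive, since its periodic points are dense. We refer to \cite{KH} for the general theory.

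Call $f$ {\it oriented} if $E^s$ and $E^u$ have orientations preserved by $f$. In that case the unstable foliation has a holonomy-invariant transverse measure, unique up to scale \cite{BM}. It defines a closed current with class $u\in H_k(M)$. In the same way $f^{-1}$ gives $s\in H_{n-k}(M)$, and by \cite{RS}
\[ f_*u=e^hu,\qquad f_*^{-1}s=e^hs,\qquad u\cdot s\neq0 .\]
We need the following standard complement.

\begin{lem}\label{lem:simple}
If $f$ is oriented, then $e^h$ is an algebraically simple eigenvalue of $f_*$ on $H_*(M)$, and all other eigenvalues have smaller modulus.
\end{lem}

\begin{proof}
By hyperbolicity there are $C>0$ and $\lambda<1$ such that $\|\Lambda^jDf^i\|\le C\lambda^i\|\Lambda^kDf^i\|$ for $j\ne k$ and $i\geq0$. Kozlovski's formula \cite{Ko} gives $\int_M\|\Lambda^kDf^i\|\le e^{ih+o(i)}$. By pairing closed forms we see that the spectral radius of $f$ in every degree $j\neq k$ is at most $\lambda e^h$.

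The map $f^i$ has $e^{ih}(1+o(1))$ fixed points \cite[Section 20.1]{KH}, all of index $(-1)^k$. By the Lefschetz formula its trace on $H_k(M)$ is $e^{ih}(1+o(1))$, and the lemma follows.
\end{proof}

In particular, for any lift of $f^p$ to a finite cover, the eigenspace for $e^{ph}$ is spanned by the transfer of $u$.

The next lemma will take care of surface groups. It combines averaging along leaves, as in Plante \cite{Pl}, with a study of superlevel sets in the manner of Bieri, Neumann and Strebel \cite{BNS}.

\begin{lem}\label{lem:free}
Let $f$ be oriented. Suppose that $a\in H^1(M)$ is the composition of an epimorphism from $\pi_1(M)$ onto the free group $\langle g_1,g_2\rangle$ with the exponent sum in $g_1$. Then $\langle a\cup b,u\rangle=0$ for every $b\in H^{k-1}(M)$.
\end{lem}

\begin{proof}
Assume that $\langle a\cup b,u\rangle\ne0$. Let $T$ be the Cayley tree of the free group, and let $\ell:T\to\R$ be the exponent sum in $g_1$, extended linearly over edges. Choose an equivariant Lipschitz map $q:\widetilde M\to T$, which is necessarily onto. We call $\eta=\ell\circ q$ the {\it height}. By a leaf we mean an unstable leaf in $\widetilde M$.

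We show first that the height is unbounded above on every leaf $L$. Represent $a,b$ by closed forms $\alpha,\beta$, and write $\alpha=d\eta'$ on $\widetilde M$, so that $\eta'-\eta$ is bounded. Suppose that $\eta'$ is bounded above on $L$. Fix $x_0\in L$, and for $\varepsilon>0$ put
\[\chi=e^{-\varepsilon^2d_L(x_0,\cdot)},\qquad w=\chi e^{\varepsilon\eta'} .\]
Polynomial growth makes $w$ integrable on $L$, so $C_\varepsilon(\theta)=\int_Lw\theta\big/\int_Lw$ defines a current on $M$. On each plaque of a fixed foliation chart, $w$ is constant up to a factor $e^{O(\varepsilon)}$. Hence any limit of $C_\varepsilon$ as $\varepsilon\to0$ is given by a non-zero holonomy-invariant transverse measure, and represents a positive multiple of $u$. On the other hand, Stokes' theorem gives
\[\Big|\int_Lw\,\alpha\wedge\beta\Big|=\frac1\varepsilon\Big|\int_Le^{\varepsilon\eta'}d\chi\wedge\beta\Big|\le{\rm const}\cdot\varepsilon\int_Lw .\]
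This contradicts $\langle a\cup b,u\rangle\ne0$.

By compactness of $M$, the height can therefore be increased by $1$, from any point, along a leaf path of uniformly bounded length. Iterating, we find $R,c>0$ with the following property. For all $x$ and $t\ge0$ there is a leaf path of length at most $R(t+1)$ from $x$ to a point of height at least $\eta(x)+t$, along which $\eta>\eta(x)-c$. We refer to this as {\it climbing} from $x$.

A {\it fork at level $r$} is a pair of points $y,y'$ of one leaf, both of height greater than $r+c$, whose images lie in different components of $\ell^{-1}(r,\infty)$. We claim that there are no forks. A fork persists in nearby leaves, and deck transformations take forks to forks. The unstable foliation of $M$ is minimal. So if one fork exists, there is $\rho$ such that for every $x$ there is a fork $y,y'$ within leaf distance $\rho$ of $x$.

Let $\kappa$ bound the change of height along paths of length $\rho$. The level $r$ of this fork is less than $\eta(x)+\kappa$. Climb from $y$ and $y'$ to two points of height at least $\eta(x)+2\kappa+c+1$, and call them the children of $x$. Their images lie in different components of $\ell^{-1}(r,\infty)$. They are joined to $x$ by leaf paths of uniformly bounded length on which $\eta>\eta(x)-\kappa-c$.

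Now repeat the construction from each child. All subsequent paths stay above height $\eta(x)+\kappa+1>r+1$. Thus descendants of different children of $x$ have images at distance at least $2$ in $T$. In generation $i$ we obtain $2^i$ uniformly separated points in a leaf ball of radius $O(i)$. This contradicts polynomial growth and proves the claim.

Consequently, for each $x\in\widetilde M$, the points of height greater than $c$ in the leaf of $x$ map into a single component $U(x)$ of $\ell^{-1}(0,\infty)$. Such points exist and persist in nearby leaves, so $U(x)$ is locally constant in $x$. Since $\widetilde M$ is connected, it is constant. Hence $\ell^{-1}(c,\infty)$ lies in one component of $\ell^{-1}(0,\infty)$. The vertices $g_1^i$ and $g_2g_1^i$, with $i>c$, show that this is false.
\end{proof}

We turn to special groups; see \cite{HW} and \cite[Section 2]{Fi} for background.

A special group $G$ embeds in a right-angled Artin group $A$ so as to act cocompactly on a convex subcomplex $X$ of the universal cover of the Salvetti complex. The vertices of $X$ are elements of $A$. Its hyperplanes are labelled by the standard generators, and crossing hyperplanes have distinct, commuting labels. The nearest point projection to a convex subcomplex is called the {\it gate map}.

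For a vertex $x$ of $X$ and a set $\Lambda$ of generators, the {\it face} $X(x,\Lambda)$ is the convex subcomplex spanned by the vertices of $X$ in the coset $xA_\Lambda$. Its stabilizer is $G(x,\Lambda)=G\cap xA_\Lambda x^{-1}$. This group has at most $\nu$ orbits of vertices in the face, where $\nu$ is the number of vertices of $X/G$. Suppose that $\Lambda$ is a {\it join}, that is, the disjoint union of two non-empty sets $\Lambda_1,\Lambda_2$ which commute with each other. Then
\[X(x,\Lambda)=X(x,\Lambda_1)\times X(x,\Lambda_2),\]
and $G(x,\Lambda_1)\times G(x,\Lambda_2)$ has finite index in $G(x,\Lambda)$.

A subgroup $G\cap yA_\Lambda y^{-1}$, with $y\in A$, is called {\it parabolic}. It is contained in $G(x,\Lambda)$, where $x$ is the gate of $y$ in $X$, with equality if $\Lambda$ is chosen minimal. Parabolic subgroups fall into finitely many conjugacy classes, are closed under taking roots, and form chains of bounded length. Their intersections and normalizers are parabolic. Each of them is a retract of a subgroup of finite index in $G$ \cite{HW}. Every double coset $HgH'$ of parabolic subgroups is closed in the profinite topology \cite[Theorem A.1]{Re}.

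A {\it virtual product} is a group with a finite-index subgroup which is a direct product of two infinite groups. Following Fioravanti \cite{Fi}, we call the maximal virtual products in $G$ {\it singular}. Let $\cP$ be the poset of non-trivial intersections of one or more singular subgroups. Unlike the family of parabolic subgroups, $\cP$ is invariant under $\Aut(G)$. The facts below are essentially in \cite{Fi}.

\begin{lem}\label{lem:structure}
Let $G$ be a non-trivial special group.
\begin{enumerate}
\item Some subgroup of finite index in $G$ is a direct product of special groups, each infinite cyclic or acylindrically hyperbolic.
\item Every virtual product in $G$ lies in a singular subgroup, and singular subgroups are parabolic.
\item There are finitely many $G$-orbits of chains in $\cP$. The stabilizer of a non-empty chain is parabolic, and has bounded orbits in every acylindrical action of $G$ on a hyperbolic space.
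\end{enumerate}
\end{lem}

\begin{proof}
Given $1\ne H\le G$, choose $G(x,\Lambda)\ge H$ with $|\Lambda|$ minimal. Write $\Lambda$ as the join of sets $\Lambda_1,\dots,\Lambda_r$ which are not joins. By minimality, the projection $H_j$ of $H$ to $xA_{\Lambda_j}x^{-1}$ lies in no proper parabolic subgroup of that group. By \cite[Theorem 2.12]{MO}, such a subgroup is infinite cyclic or acylindrically hyperbolic. Also $X(x,\Lambda_j)$ contains $H_jx$, so $G(x,\Lambda_j)$ is infinite.

For $H=G$, the group $G(x,\Lambda_j)$ has finite index in $H_j$, and we obtain (1). If $H$ is a virtual product, it is neither cyclic nor acylindrically hyperbolic \cite[Section 7]{Os}. Then $r\ge2$, so $G(x,\Lambda)$ is a virtual product. As chains of parabolic subgroups have bounded length, (2) follows.

A parabolic subgroup $P$ acts cocompactly on a face, so it contains only finitely many $P$-conjugacy classes of parabolic subgroups. Choosing the members of a chain from the top down, we get finitely many orbits. The stabilizer of a chain is an intersection of normalizers, hence parabolic. In an acylindrical action, a subgroup with unbounded orbits is not a virtual product and has no infinite normal subgroup with bounded orbits \cite[Theorem 1.1 and Section 7]{Os}. So the members of $\cP$ have bounded orbits, and so do their normalizers.
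\end{proof}

Call a face {\it small} if its stabilizer is trivial or lies in a singular subgroup. Let $Y$ be the graph on the vertices of $X$ in which two vertices are joined if they are adjacent in $X$ or lie in a common small face. This graph is usually not locally finite, and the next lemma compensates for that. By the {\it hull} of a set of vertices we mean the smallest convex subcomplex of $X$ containing it.

\begin{lem}\label{lem:cover}
For every $m$ there is $J$ with the following property. If $Z$ is the vertex set of a connected subgraph of $Y$ and $|Z|\le m$, then the vertices of the hull of $Z$ can be covered by at most $J$ small faces.
\end{lem}

\begin{proof}
We first check that the gate map $\pi$ to a face $D'$ sends edges of $Y$ to edges or vertices. This is clear for edges of $X$. Let $x,y$ lie in a small face $X(x,\Delta)$, and let $\Theta$ be the set of labels of the hyperplanes separating $\pi x$ from $\pi y$. These hyperplanes separate $\{x,\pi x\}$ from $\{y,\pi y\}$, so $\Theta\subseteq\Delta$. Let $z\in X(x,\Delta)$ be the median of $x,y,\pi x$. A hyperplane separating $z$ from $\pi x$ separates $\{x,y\}$ from $\{\pi x,\pi y\}$, and so it crosses all the previous hyperplanes. Therefore $G(\pi x,\Theta)=G(z,\Theta)\le G(x,\Delta)$. The face $X(\pi x,\Theta)$ is thus small, and it contains $\pi x$ and $\pi y$.

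Let $C$ be the hull of $Z$ and let $\Lambda$ be the set of labels of its hyperplanes. We argue by induction on $|\Lambda|$. The face $D=X(z_0,\Lambda)$, for $z_0\in Z$, contains $C$, so we may assume that $D$ is not small. It suffices to cover the vertices of $C$ by boundedly many faces $D'=X(x,\Lambda')$ with $\Lambda'\subsetneq\Lambda$. Indeed, $C\cap D'$ lies in the hull of the image of $Z$ under the gate map to $D'$, and the inductive hypothesis applies to this image.

Suppose that $\Lambda$ is the join of $\Lambda_1$ and $\Lambda_2$. Since $D$ is not small, one of the groups $G(z_0,\Lambda_j)$ is trivial, say the second. Then $X(z_0,\Lambda_2)$ has at most $\nu$ vertices, and at most $\nu$ faces $X(x,\Lambda_1)$ cover the vertices of $D$.

Suppose now that $\Lambda$ is not a join. Every hyperplane of $C$ partitions $Z$ into two non-empty parts. Say that a vertex $z$ of $C$ is {\it $v$-interior} if it lies between two hyperplanes of $C$ labelled $v$ which induce the same partition. We claim that no vertex $z$ is $v$-interior for all $v\in\Lambda$.

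Otherwise, choose such a pair of hyperplanes for each $v$, and let $p(v)$ be its partition. Let $v,v'$ be non-commuting labels with $p(v)\ne p(v')$. Then $Z$ meets at least three of the four quadrants determined by these partitions. We can choose one hyperplane from each pair so that $z$ lies in the fourth quadrant. The chosen hyperplanes then cross, which is impossible. So $p(v)=p(v')$ whenever $v,v'$ do not commute. As $\Lambda$ is not a join, all the $p(v)$ coincide.

Some edge of $Y$ joins points $x,y\in Z$ in opposite parts of this common partition. These points are separated by at least two hyperplanes of each label in $\Lambda$. Hence they are not adjacent in $X$, and they lie in a small face $X(x,\Delta)$ with $\Delta\supseteq\Lambda$. This makes $D$ small, and the contradiction proves the claim.

The hyperplanes of $C$ labelled $v$ are disjoint, so they are dual to a finite tree, which is spanned by the image of $Z$. If a vertex of $C$ maps to a vertex of valence two outside the image of $Z$, then it is $v$-interior. The tree has at most $2m$ other vertices, and the vertices of $C$ above any one of them lie in a single face $X(x,\Lambda\setminus\{v\})$. By the claim, at most $2m|\Lambda|$ such faces cover the vertices of $C$.
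\end{proof}

Special groups are hierarchically hyperbolic \cite{BHS}. We use the action constructed by Abbott, Behrstock and Durham \cite[Sections 3 and 5]{ABD}. In our setting, $G$ acts acylindrically on a $\delta$-hyperbolic geodesic space $Y_0$, which is equivariantly quasi-isometric to the space obtained from $X$ by coning off a family of subsets. Each of these subsets lies within a uniform distance of a point or of a convex subcomplex that is a product of two unbounded factors. The labels of two such factors form a join, so the product lies in a small face. It follows that a bound on the distance in $Y_0$ between two vertices of $X$ gives a bound on their distance in $Y$.

The following is the Bestvina--Paulin argument. For acylindrical actions the analysis of arc stabilizers is due to Groves and Hull \cite{GH}, and we include the case that we need.

\begin{lem}\label{lem:limit}
Let $G$ be an acylindrically hyperbolic special group which does not split over a trivial or infinite cyclic subgroup, and let $S$ be a finite generating set. There is a constant $R$ such that for every $\psi\in\Aut(G)$ some vertex $x$ satisfies $d_Y(x,\psi(g)x)\le R$ for all $g\in S$.
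\end{lem}

\begin{proof}
It is enough to prove this in $Y_0$. Suppose that there are automorphisms $\psi_i$ for which
\[\lambda_i=\inf_{x\in Y_0}\max_{g\in S}d(x,\psi_i(g)x)\]
tends to infinity. Choose $x_i$ realizing the infimum up to $1$, and a non-principal ultrafilter $\omega$. The ultralimit of $(Y_0,d/\lambda_i,x_i)$ is an $\R$-tree $T$, on which $G$ acts through the $\psi_i$. By the definition of $\lambda_i$ there is no global fixed point.

Let $g\ne1$ fix an arc of $T$ pointwise. The arc is a limit of geodesics $c_i$ of length comparable to $\lambda_i$. For any $g'$ fixing the arc, $\psi_i(g')$ moves the ends of $c_i$ by $o(\lambda_i)$. By hyperbolicity, for $\omega$-almost all $i$, it acts on the middle third of $c_i$ as a shift by its stable translation length, with an error depending only on $\delta$.

If $\psi_i(g)$ were not loxodromic for $\omega$-almost all $i$, then arbitrarily many of its powers would move the middle third by $O(\delta)$. Since $G$ is torsion-free, this contradicts acylindricity. So $\psi_i(g)$ is loxodromic, and the commensurator $E(g)$ of $\langle g\rangle$ in $G$ is infinite cyclic. If $g'$ also fixes the arc, then the images of the commutators $[g^j,g']$ move the middle third by $O(\delta)$. By acylindricity two of them coincide, whence $g'\in E(g)$.

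Thus a non-trivial arc stabilizer lies in an infinite cyclic group, which also contains its normalizer and the stabilizers of all subarcs. In particular the action is stable. By \cite[Theorem 9.5]{BF}, either the minimal subtree is a line, or $G$ splits over an $E$-by-cyclic group where $E$ fixes an arc. In the first case $G$ is solvable, and in the second the edge group is trivial or infinite cyclic. Both are excluded by hypothesis.
\end{proof}

We can now locate the source of exponential growth in homology. For the growth of word length, a related reduction to singular subgroups is carried out in \cite{Fi}.

\begin{lem}\label{lem:key}
Let $G$ be as in Lemma \ref{lem:limit}, and let $\varphi\in\Aut(G)$ have an eigenvalue $\mu$ on $H_*(G)$ with $|\mu|>1$. Then there are $p\ge1$, an automorphism $\psi$ in the outer class of $\varphi^p$, and a stabilizer $H$ of a non-empty chain in $\cP$, such that $\psi(H)=H$ and $\mu^p$ is an eigenvalue of $\psi$ on $H_*(H)$.
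\end{lem}

\begin{proof}
Write $H^G_*$ for Borel equivariant homology. Let $|\cP|$ be the order complex of $\cP$, and let $c|\cP|$ be the cone on it (a point if $\cP$ is empty). There is an $\Aut(G)$-equivariant exact sequence
\[H_*^G(|\cP|)\longrightarrow H_*(G)\stackrel{j}{\longrightarrow}H^G_*(c|\cP|,|\cP|).\]
We will show that $\Aut(G)$ has bounded orbits in the finite-dimensional image of $j$.

Fix $r>\sqrt{\dim X}$. Let $\cU$ be the family of open $r$-neighbourhoods of small faces in the CAT(0) metric, indexed by these faces. Vertices are small faces, so $\cU$ is a locally finite cover of $X$ by convex sets. Its nerve $W$ is a contractible $G$-complex with finitely many orbits of simplices. Since parabolic subgroups are closed under roots, the stabilizer of a simplex fixes its vertices.

Let $W'$ be the subcomplex of simplices with non-trivial stabilizer. To such a simplex assign the intersection of all singular subgroups containing its stabilizer. This assignment reverses inclusions, so it defines an equivariant map from the barycentric subdivision of $W'$ to $|\cP|$. As $G$ acts freely outside $W'$, the map extends equivariantly to $W\to c|\cP|$. Hence $j$ factors through
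\[j':H_*(G)=H_*^G(W)\longrightarrow H_*^G(W,W')=H_*(W/G,W'/G).\]
The last group is computed by a finite-dimensional chain complex. Given $z\in H_*(G)$, it suffices to represent the classes $j'(\psi_*z)$, for $\psi\in\Aut(G)$, by chains of bounded $\ell^1$-norm.

Fix $\psi$, and let $x$ be given by Lemma \ref{lem:limit}. For a simplex $\tau=(g_0,\dots,g_q)$ of the homogeneous bar complex of $G$, let $C_\tau$ be the hull of $\{\psi(g_0)x,\dots,\psi(g_q)x\}$. These points lie in a connected subgraph of $Y$ whose size is bounded independently of $\psi$. By Lemma \ref{lem:cover}, $C_\tau$ is covered by a subfamily $\cU_\tau$ of $\cU$ whose size is bounded independently of $\psi$. Choosing on orbit representatives, by induction on $q$, we can also arrange that $\cU_{g\tau}=\psi(g)\cU_\tau$ and that $\cU_{\tau'}\subseteq\cU_\tau$ for every subsimplex $\tau'$ of $\tau$.

Let $W_\tau\subseteq W$ be the nerve of the cover $\{U\cap C_\tau:U\in\cU_\tau\}$ of $C_\tau$. It is contractible, because all these sets are convex. Moreover $W_{\tau'}\subseteq W_\tau$ and $W_{g\tau}=\psi(g)W_\tau$. The acyclic carrier construction gives an augmentation-preserving chain map $\theta$ from the bar complex to the chains of $W$, with $\theta(g\tau)=\psi(g)\theta(\tau)$ and $\theta(\tau)$ supported in $W_\tau$.

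There are only finitely many simplicial complexes with a given number of vertices. So at each step we can fill $\theta(\partial\tau)$ by a chain $\theta(\tau)$ whose norm is bounded independently of $\psi$. Applied to a fixed cycle representing $z$, the map $\theta$ yields the required representative of $j'(\psi_*z)$.

It follows that $\mu$ is an eigenvalue of $\varphi$ on $\ker j$, and therefore on $H_*^G(|\cP|)$. The filtration of $|\cP|$ by skeleta gives a $\varphi$-equivariant spectral sequence converging to this group. Its first page is $\bigoplus_\sigma H_*(G_\sigma)$, where $\sigma$ runs over representatives of the finitely many orbits of non-empty chains, and $G_\sigma$ is the stabilizer. This space is finite-dimensional, and $\mu$ is an eigenvalue on it. A power $\varphi^p$ preserves every orbit of chains. It acts on each summand through an automorphism in its outer class which fixes $\sigma$, and one of the summands has the eigenvalue $\mu^p$.
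\end{proof}

We come to the main result.

\begin{thm}\label{thm:main}
Let $N$ be a closed aspherical manifold whose fundamental group is virtually special and not virtually abelian. Let $F$ be a closed manifold, possibly a point. Then no closed manifold homotopy equivalent to $N\times F$ admits a transitive Anosov diffeomorphism.
\end{thm}

\begin{proof}
Suppose that $f:M\to M$ is such a diffeomorphism. We may pass to a finite cover and a lift of a power of $f$. So we may assume that $f$ is oriented and, by Lemma \ref{lem:structure}(1), that $M\simeq BG\times B$. Here $G$ is an acylindrically hyperbolic special group and $B$ is a connected finite complex. Being a direct factor of a Poincar\'e duality group, $G$ is itself one \cite{JW}. Its dimension $d$ is at least $2$, and we may assume that it is orientable.

Write $\pi_1(M)=G\times K$, with projection $\pi$ onto $G$, and let $\Phi$ be an automorphism induced by $f$. We claim that a power of $\Phi$ preserves $K$. The subgroups $\pi\Phi^i(G)$ and $\pi\Phi^i(K)$ commute and generate $G$. Since $G$ has trivial centre and is not a direct product, one of them is trivial. If $\pi\Phi^i(G)=1$ for all $i\neq0$, then $(\pi\Phi^{-1},\dots,\pi\Phi^{-m})$ maps $\pi_1(M)$ onto $G^m$ for every $m$. This is impossible, because a non-trivial special group has infinite abelianization. So $\Phi^i(K)\le K$ for some $i\ne0$. Equality holds because $G$ is finitely generated and residually finite, hence Hopfian. We replace $f$ by $f^{|i|}$.

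Let $\widehat M\simeq B$ be the cover of $M$ with fundamental group $K$. A lift $\widehat f$ of $f$ induces an automorphism $\varphi$ of the deck group $G$. For $H\le G$ put $M_H=\widehat M/H\simeq BH\times B$. If an automorphism $\psi$ in the outer class of $\varphi^p$ preserves $H$, then the corresponding lift of $f^p$ acts on $M_H$.

The group $G$ acts trivially on $H_*(\widehat M)$. When $H_*(H)$ is finite-dimensional, the K\"unneth formula shows that the spectral sequence of the covering $\widehat M\to M_H$ degenerates. Therefore
\begin{quote}
$(*)$ the eigenvalues of this lift on $H_*(M_H)$, counted with multiplicity, are the products of those of $\psi$ on $H_*(H)$ and those of $\widehat f^{\,p}$ on $H_*(\widehat M)$.
\end{quote}
Take $H=G$. By Lemma \ref{lem:simple}, $\varphi$ has exactly one eigenvalue $\mu$ of largest modulus on $H_*(G)$. Its eigenvalues on $H_0(G)$ and $H_d(G)$ both have modulus one, so $|\mu|>1$. The spectral radius of $\widehat f$ on $H_*(\widehat M)$ is $e^h/|\mu|<e^h$.

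Suppose first that $d=2$. Then $G$ is the fundamental group of a closed orientable surface of genus at least two \cite{Ec}. Let $I$ be the ideal of $H^*(M)$ generated by $H^1(G)$. The quotient $H^*(M)/I$ is $H^*(\widehat M)$, so the eigenclass of $f^*$ with eigenvalue $e^h$ belongs to $I$. It pairs non-trivially with $u$, since the eigenvalue is simple. But every member of the standard basis of $H^1(G)$ has the form required in Lemma \ref{lem:free}. So $u$ annihilates $I$, a contradiction.

Suppose now that $d\ge3$. Then $G$ does not split over a trivial or cyclic subgroup. Indeed, the vertex groups would have infinite index, and hence cohomological dimension less than $d$ \cite{St}, and the Mayer--Vietoris sequence would give $H^d(G)=0$.

Let $p,\psi,H$ be given by Lemma \ref{lem:key}. By $(*)$, the action on $H_*(M_H)$ has an eigenvalue of modulus $e^{ph}$. The parabolic subgroup $H$ is a retract of a finite-index subgroup $G'$ of $G$. After replacing $\psi$ by a power, we may assume that $\psi(G')=G'$. The map $H_*(M_H)\to H_*(M_{G'})$ is then injective and equivariant. Applying Lemma \ref{lem:simple} to $M_{G'}$, we obtain an eigenvector $z\in H_k(M_H)$, with eigenvalue $e^{ph}$, which projects to a non-zero multiple of $u$. The same argument for $f^{-1}$ gives a chain stabilizer $H'$ and an eigenvector $z'\in H_{n-k}(M_{H'})$ which projects to a non-zero multiple of $s$.

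Choose compact sets $C,C'\subseteq\widehat M$ whose images in $M_H$ and $M_{H'}$ contain cycles representing $z$ and $z'$. The set
\[\Omega=\{g\in G:C\cap gC'\ne\emptyset\}\]
is finite. We will show that $G=H\Omega H'$.

Let $Q$ be a normal subgroup of finite index in $G$. Transfer $z$ to $M_{H\cap Q}$ and push it forward to a class $z_Q\in H_k(M_Q)$. This class is non-zero, as it projects to a non-zero multiple of $u$. A power of $\psi$ preserves $Q$, and $z_Q$ is an eigenvector for the largest eigenvalue of the corresponding Anosov diffeomorphism of $M_Q$. By Lemma \ref{lem:simple}, $z_Q$ is a non-zero multiple of the transfer of $u$. Likewise $z'$ gives a class $z'_Q$ which is a non-zero multiple of the transfer of $s$. Transfers are invariant under deck transformations, and $u\cdot s\ne0$. Therefore
\[z_Q\cdot g_*z'_Q\ne0\qquad\text{for every }g\in G .\]
These two classes are represented by cycles in the images of $HC$ and $gH'C'$. The images must therefore meet in $M_Q$, which means that $Qg$ meets $H\Omega H'$.

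Since $Q$ and $g$ are arbitrary, $H\Omega H'$ is dense in the profinite topology of $G$. It is also closed, being a finite union of double cosets of parabolic subgroups. Hence $G=H\Omega H'$. By Lemma \ref{lem:structure}(3), $G$ then has bounded orbits in every acylindrical action on a hyperbolic space. This contradicts the acylindrical hyperbolicity of $G$.
\end{proof}

Tori show that virtually abelian groups must be excluded from the theorem. For these groups the classical results apply, and we obtain a classification.

\begin{cor}
Let $f$ be a transitive Anosov diffeomorphism of a closed aspherical manifold $M$ with virtually special fundamental group. Then $M$ is homeomorphic to a flat manifold, and $f$ is topologically conjugate to an affine automorphism.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, the torsion-free group $\pi_1(M)$ is virtually abelian. So $M$ is homotopy equivalent to a flat manifold. It is homeomorphic to one by \cite{FH} in dimensions at least five, by \cite{FQ} in dimension four, and by \cite{Fr,Ne} in lower dimensions. The conjugacy is given by the theorem of Franks and Manning \cite{Fr,Ma}, which does not depend on the choice of smooth structure.
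\end{proof}

Smale \cite{Sm} asked whether a manifold with an Anosov diffeomorphism must be covered by Euclidean space. Davis \cite{Da} used Coxeter groups, which may be taken right-angled, to construct closed aspherical manifolds that are not. The right-angled examples give no transitive counterexample, even after taking products.

\begin{cor}
Let $N$ be a closed aspherical manifold whose fundamental group is commensurable with a right-angled Coxeter group that is not virtually abelian. Then for no closed manifold $F$ does $N\times F$ admit a transitive Anosov diffeomorphism. In particular, it admits no volume-preserving one.
\end{cor}

\begin{proof}
Right-angled Coxeter groups are virtually special \cite{HW}, so Theorem \ref{thm:main} applies. A volume-preserving Anosov diffeomorphism has no wandering points, and is therefore transitive.
\end{proof}

Closed hyperbolic surfaces satisfy the hypothesis on $N$, so this includes the transitive case of the question of Gogolev and Lafont mentioned in the introduction.

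\end{document}
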